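\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\T}{\mathcal T}
\newcommand{\Sc}{\mathcal S}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Variational Estimates for the Trilinear Hilbert Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $q$-variation of the smoothly truncated trilinear Hilbert transform, with arbitrary distinct nonzero slopes, maps $L^{p_1}\times L^{p_2}\times L^{p_3}$ to $L^p$ for all $q>2$, provided $2<p_j\le\infty$ and $1/p=\sum 1/p_j>1/2$. For sharp truncations this holds for all large $q$. Hence the maximal truncation is bounded, and the ergodic trilinear Hilbert transform converges almost everywhere.
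\end{abstract}
\maketitle

\section{Introduction}

Variational inequalities originate in L\'epingle's theorem on martingales \cite{Lep}. Following Bourgain \cite{Bou}, they are used to prove almost everywhere convergence when no dense class is available; see \cite{CJRW} for linear singular integrals. Lacey and Thiele \cite{LT} bounded the bilinear Hilbert transform, Lacey \cite{La} bounded its maximal truncation, and Demeter \cite{De} proved that its ergodic version converges. Do, Oberlin and Palsson \cite{DOP} bounded the $q$-variation of its smooth truncations for $q>2$. Building on Becker and Durcik \cite{BD}, Zeng and Fan \cite{ZF} recently did the same for sharp truncations.

This paper concerns the trilinear problem. Fix distinct nonzero real numbers $b_1,b_2,b_3$, and for $f=(f_1,f_2,f_3)$ set
\[
H_\varepsilon f(x)=\int_{|t|>\varepsilon}f_1(x-b_1t)f_2(x-b_2t)f_3(x-b_3t)\,\frac{dt}t .
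\]
Tao \cite{Tao} and Durcik, Kova\v c and Thiele \cite{DKT} found cancellation between the scales of this operator. A recent preprint of OpenAI \cite{O1} bounds the principal value from $L^3\times L^3\times L^3$ to $L^1$ for the slopes $1,2,3$, and Hu \cite{Hu} extended the range of exponents. We know of no earlier bound for the maximal truncation or the variation.

Let $\chi$ be smooth and even, with $\chi=0$ on $[-1,1]$ and $\chi=1$ outside $[-2,2]$. Define $H^\chi_\varepsilon$ in the same way, with kernel $\chi(t/\varepsilon)/t$. We write
\[
V_q(u_\varepsilon)=\sup_{\varepsilon_0<\dots<\varepsilon_n}\Big(\sum_k|u_{\varepsilon_{k+1}}-u_{\varepsilon_k}|^q\Big)^{1/q}.
\]

\begin{thm}\label{main}
Let $2<p_1,p_2,p_3\le\infty$ and $1/p=\sum_j1/p_j>1/2$. For every $q>2$,
\[
\|V_q(H^\chi_\varepsilon f)\|_{L^p(\mathbb R)}\lesssim\prod_{j=1}^3\|f_j\|_{L^{p_j}(\mathbb R)}.
\]
There is $q_0<\infty$ such that $V_q(H_\varepsilon f)$ obeys the same bound for $q>q_0$. In particular, so does $\sup_\varepsilon|H_\varepsilon f|$, and $\lim_{\varepsilon\to0}H_\varepsilon f$ exists almost everywhere.
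\end{thm}

Our argument does not give $q_0=2$, as \cite{ZF} does for two functions.

\begin{cor}\label{erg}
Let the $b_j$ be integers, let $T$ be an invertible measure-preserving transformation of a probability space, and let $f_j\in L^{p_j}$ with exponents as above. For large $q$ the sequences
\[
\sum_{0<|n|\le N}\frac1n\prod_{j=1}^3f_j(T^{b_jn}x),\qquad \frac1N\sum_{n=1}^N\prod_{j=1}^3f_j(T^{b_jn}x)
\]
have $q$-variation in $L^p$, and so converge almost everywhere.
\end{cor}

For the averages, convergence was proved for mixing systems in \cite{O3}.

We write $H_\varepsilon=H^\chi_\varepsilon+E_\varepsilon$ and treat the two terms separately. Both rest on Theorem~\ref{local}, which bounds the associated form by a power of the uniformity of any one input, independently of the number of scales. Its proof uses neither the theorem of \cite{O1} nor an inverse theorem. When one input is an \emph{atom}, the form becomes a triangular Hilbert form. The resulting estimate is exactly critical. It gains a power as long as the rank of the atom does not drop, and a drop in rank costs only a small error in $L^2$.

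Several ideas are borrowed. The local forms, and the absorption of a constant defined for finitely many scales, follow \cite{O1}. Lemma~\ref{rank} plays the role of the compression lemma there. Section~2 adapts the matrix energy argument of \cite{O2}. Removing structured parts to lower the order of a form goes back to Gowers \cite{Go} and Walsh \cite{Wa}. We also use Cuculescu's projections \cite{Cu} and decompositions of Rademacher--Menshov and Christ--Kiselev \cite{CK} type.

Section~2 estimates triangular forms, Section~3 treats atoms, and Section~4 proves the local estimate. Sections~5 and~6 treat $H^\chi_\varepsilon$ and $E_\varepsilon$.

\smallskip
\noindent\emph{Notation.} Constants may depend on the slopes, the exponents and $\chi$. We write $e(x)=e^{2\pi ix}$, $\M$ for the maximal operator, $\M_rf=(\M|f|^r)^{1/r}$, and $S_r$ for the Schatten class.

A \emph{tree} is a finite family of dyadic intervals (or squares) that has a largest member, its \emph{top}, and contains everything between any member and the top. Its \emph{leaves} are the maximal dyadic subintervals of the top that are not in the tree. A partition of a tree into trees has \emph{packing} $M$ if the tops inside any $J$ have total measure at most $M|J|$. Packings add under common refinement.

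\section{Estimates for triangular forms}

In this section we bound triangular forms by Schatten norms. Let $X_0,X_1,X_2$ be measure spaces, each with a real coordinate $x_i$. Let $K_i$ be an $L^2$ kernel on the product of the two spaces other than $X_i$. Fix linear coordinates on the plane $p_0+p_1+p_2=0$. For a dyadic square $Q$ in this plane, with side $\ell$ and center $p$, put
\begin{gather*}
\Delta_Q=\int(\partial_{x_0}\partial_{x_1}\partial_{x_2}\Psi_Q)\,K_0K_1K_2,\\
\|K_i\|_{r,Q}=\sup_{n\ge1}n^{-10}\ell^{-1}\big\|K_i\mathbf 1_{\{|x_j-p_j|\le n\ell,\ j\neq i\}}\big\|_{S_r}.
\end{gather*}
Here $\Psi_Q$ is a $C^{90}$ bump function adapted to a cube of side $O(\ell)$ about $p$.

\begin{lem}\label{tri}
Let $Q$ range over a tree with top $Q_0$, and let $\|K_i\|_{2,Q}\le1$.

\emph{(a)} If $\|K_i\|_{4,Q}\le\beta_i\le1$ for $i=1,2$, then
\[
\sum|Q||\Delta_Q|\lesssim\beta_1\beta_2\log(2/\beta_1\beta_2)|Q_0|.
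\]

\emph{(b)} Let $K_0$ depend on the piece of a partition with packing $M$. If $\|K_0\|_{2,Q}\le M^{-1/2}$ and $\|K_0\|_{4,Q}\le\beta M^{-1/2}$ with $\beta\le1$, then $\sum|Q||\Delta_Q|\lesssim\beta^{1/2}|Q_0|$.
\end{lem}

\begin{proof}
By a Fourier expansion we may replace the derivative of $\Psi_Q$ by a product of real, $L^1$-normalized bumps $\psi_i(x_i)$ of mean zero. Let $\varphi_\ell(x)=e^{-|x|/\ell}/2\ell$. For any $p\in Q$, weight $X_i$ by $\varphi_\ell(x_i-p_i)$ and view the kernels as operators. Then
\[
\Delta_Q=\tr(h_0K_2h_1K_0h_2K_1),
\]
where $h_i=\psi_i/\varphi_\ell(\cdot-p_i)$ is bounded.

Fix thresholds $t_0,t_1,t_2$. At the vertex $X_i$, let $G,G'$ be the Gram operators of the two adjacent operators $K_j/t_j$. Put $T=(G+G')/2$, $\tilde T=T/(1+T)$ and $\mathcal D=\sum_i\tr(\tilde Th_i\tilde Th_i)$.

Let the thresholds run through sequences $t_{i,n}\downarrow0$ that start above $\|K_i\|$ and have bounded ratios. Let $K_i^n$ be the part of $K_i$ with singular values in $(t_{i,n+1},t_{i,n}]$. The trace splits into terms with one factor $K_i^n$ and two tails $K_j'$ of norm at most $t_{j,n}$. If $\Pi,\Pi'$ are the support projections of $K_i^n$, such a term is
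\[
O\big(t_{i,n}\|\Pi hK_j'\|_{S_2}\|K_k'h\Pi'\|_{S_2}\big).
\]
Since $x/(1+x)$ is operator monotone, $\Pi\lesssim\tilde T$ and $K_j'K_j'^*\lesssim t_{j,n}^2\tilde T$, and likewise at the other vertex. Hence
\begin{equation}\label{alg}
|\Delta_Q|\lesssim\sum_nt_{0,n}t_{1,n}t_{2,n}\,\mathcal D_n(p).
\end{equation}

We now sum $\mathcal D$ at the vertex $X_0$, for fixed thresholds. The function $\Phi(T)=\tr(T-\log(1+T))$ is convex and at most $\min(\tr T,\tr T^2)$. Let $E(\ell,\ell';p)$ be the value of $\Phi(T)$ when $X_0$ has window width $\ell$, the other two spaces have width $\ell'$, and the centers are $p\in\mathbb R^3$. We have $\varphi_\ell=\E\varphi_{\ell/2}(\cdot-\ell U)$, where $U$ has law $\frac14\delta_0+\frac34\varphi_1$.

Write $T=YY^*$. Then $\Phi(T)=\Phi(Y^*Y)$, and $Y^*Y$ is linear in the window on $X_0$. Also $\psi_0=\varphi_{\ell/2}*(\psi_0-\ell^2\psi_0''/4)$. So for small $c>0$ the windows $\varphi_\ell(1\pm ch_0)$ are mixtures of translates of $\varphi_{\ell/2}$, and the two mixing laws average to that of $\ell U$. Convexity and the inequality $-\log\det(1-B^2)\ge\tr B^2$ give
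\begin{equation}\label{row}
\tr(\tilde Th_0\tilde Th_0)\lesssim\E E(\tfrac\ell2,\ell;p+\ell(U,0,0))-E(\ell,\ell;p).
\end{equation}

The operators $G,G'$ are linear in the other two windows. The Bregman divergence of $\Phi$ is twice the relative entropy of Gaussians with covariances $1+G$. By data processing, the divergence of $T$ is at most the sum of those of $G$ and $G'$. So for \emph{any} coupling $(U',U'')$ of two copies of $U$,
\begin{equation}\label{col}
0\le\E E(\tfrac\ell2,\tfrac\ell2;p+\ell(0,U',U''))-E(\tfrac\ell2,\ell;p)\le\mathcal G(p).
\end{equation}
Here $\mathcal G$ is the expected increase of $\Phi(G)+\Phi(G')$ in the same step.

We use the coupling $U''=-U'$, and a coupling for which $U'+U''$ has the law of $U$. The latter exists because $U$ is a mixture of centered uniform laws: for $V$ uniform on $[-1,1]$, both $V-\operatorname{sgn}V$ and $2V-\operatorname{sgn}V$ are uniform. Let $\mathcal E$ be the integral of $E$ over the plane, and $\bar{\mathcal E}$ its expected integral over the plane shifted by $(\ell U,0,0)$. Then \eqref{col} gives
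\[
\bar{\mathcal E}(\tfrac\ell2,\ell)\le\bar{\mathcal E}(\tfrac\ell2,\tfrac\ell2)\le\mathcal E(\tfrac\ell2,\ell)+\textstyle\int\mathcal G\le\mathcal E(\tfrac\ell2,\tfrac\ell2)+\int\mathcal G.
\]
Add to the right side of \eqref{row} the pointwise slack in these three steps, and the increase of $\Phi(G)+\Phi(G')$ when the window on $X_0$ is refined. The result is a fixed linear combination of shifted energies. Its integral is exactly $\int(\tilde E_{\ell/2}-\tilde E_\ell)$, where $\tilde E=\Phi(T)+\Phi(G)+\Phi(G')$.

Integrate instead over the union $\Omega_\ell$ of the squares of side $\ell$ in the tree. Put
\[
\mathfrak e=\sup_Q\sum_i\min\big(t_i^{-2}\|K_i\|_{2,Q}^2,\ t_i^{-4}\|K_i\|_{4,Q}^4\big).
\]
The shifts have exponential tails, and the energies grow polynomially away from $\Omega_\ell$. So the shifts cause an error $O(\mathfrak e\,\ell\,|\partial\Omega_\ell|)$. Each boundary edge lies on the boundary of a leaf or of $Q_0$, whence $\sum_\ell\ell|\partial\Omega_\ell|\lesssim|Q_0|$. Telescoping yields $\sum_Q\int_Q\mathcal D\lesssim\mathfrak e|Q_0|$.

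For (a), take $t_0\approx2^{-n}$ and $t_i\approx\min(t_0,\beta_it_0^{1/2})$. Then $\mathfrak e\lesssim t_0^{-2}$, and \eqref{alg} gives $\sum_n\min(t_0,\beta_1\beta_2)$.

For (b), write each energy as its value at $K_0=0$ plus a difference. Telescope the first part over the whole tree and the second over each piece. For positive operators,
\[
0\le\Phi(B+B')-\Phi(B')\le\min\big(\tr B,\ \|B\|_{S_2}(\tr B')^{1/2}+\tr B^2\big).
\]
With $t_1=t_2=t\approx2^{-n}$ and $t_0=\beta^{1/2}t$, the $n$th term of \eqref{alg} therefore contributes
\[
O\big(\beta^{1/2}t+\beta^{-1/2}t\min(1,\beta^2/t+\beta^3/t^2)\big)|Q_0|.
\]
These terms sum to $O(\beta^{1/2}|Q_0|)$.
\end{proof}

Suppose that the bounds for $K_i$ hold only after division by $\inf_Qg_i$, for some functions $g_i$. Stopping whenever one of these infima doubles gives the same estimates with $\int_{Q_0}g_0g_1g_2$ in place of $|Q_0|$.

\section{Estimates for atoms}

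In this section we define the local forms and estimate them when one input is structured. Put $b_0=0$, $y_j=x-b_jt$ and $\partial_j=b_j\partial_x+\partial_t$. Then $\partial_jy_j=0$, and any two of the $y_j$ are coordinates. For each dyadic $I$, fix a function $\Psi_I$ supported where all $y_j\in I$, whose derivatives of order $n\le100$ are bounded by $|I|^{-n}$. Set
\[
\Delta_I=|I|^2\iint(\partial_0\partial_1\partial_2\partial_3\Psi_I)\prod_{j=0}^3f_j(y_j)\,dx\,dt,\qquad\Lambda_\T=\sum_{I\in\T}|I||\Delta_I|.
\]
The four slots play the same role, and we list the arguments in any convenient order.

Let $\|f\|_I=(\fint_I|f|^2)^{1/2}$, and call $\max_{I\in\T}\|f\|_I$ the \emph{size} of $f$ on $\T$. By Cauchy--Schwarz, $|\Delta_I|\lesssim\prod\|f_j\|_I$. We consider only trees with at most $K$ generations. Let $A\ge1$ be the least constant such that $\Lambda_\T\le A|J|$ for trees with top $J$ and inputs of size at most one. It is finite, and no other constant will depend on $K$. If three inputs have size at most one, stopping times and Kolmogorov's inequality give
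\begin{equation}\label{top}
\Lambda_\T\lesssim A\int_J\max_{x\in I\in\T}\|f_0\|_I\,dx\lesssim A|J|\,\|f_0\|_J.
\end{equation}

For $z=(\sigma,\xi)$ let $W_zf(x)=e(\xi x)f(x-\sigma)$ and $\pi_f(z)=|\langle f,W_zf\rangle|^2$. Thus $\pi_f\le\|f\|_2^4=\int\pi_f$. We consider densities $\nu(z)\ge0$ and weights $w(\sigma)$ such that, for all intervals $\Xi$,
\begin{equation}\label{adm}
\int\nu(\sigma,\xi)\,d\xi\le w(\sigma),\qquad\int_\Xi\nu(\sigma,\xi)\,d\xi\le w^*(\sigma,1/|\Xi|).
\end{equation}
Here $w^*(\sigma,\ell)=\sup_{r\ge\ell}\fint_{\sigma-r}^{\sigma+r}w$. Call $\nu$ \emph{admissible} if it is supported in $|\sigma|\le1$ and \eqref{adm} holds with $\int w\le1$. This forces $\nu\le1$. For $f$ supported in $[0,1]$, let
\[
N(f)^4=\sup_{\nu\text{ admissible}}\iint\pi_f(z-z')\nu(z)\nu(z')\,dz\,dz'.
\]
The double integral equals $\|\Theta\|_{S_2}^2$, where $\Theta=\int W_z^*f\otimes\overline{W_z^*f}\,\nu(z)\,dz$.

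\begin{lem}\label{loc}
Let $f$ be supported in $[0,1]$, with $\|f\|_2\le1$.

\emph{(a)} Let $D$ be a fixed invertible diagonal matrix. Assume \eqref{adm}, and let $w^*(\cdot,1)\le m$ on an interval $S$ of bounded length. Then the integral of $\pi_f^n(D(z-z'))\nu(z)\nu(z')$ over $\sigma,\sigma'\in S$ is $O(m^2N(f)^4)$ for $n=1$, and $O_n(m^2\int\pi_f^n)$ for every $n$.

\emph{(b)} If $g$ is supported in an interval of bounded length, then $f(y_0)g(y_1)$, as a kernel in $(y_2,y_3)$, has $S_4$ norm $O(N(f)^{1/2}\|g\|_2)$.
\end{lem}

\begin{proof}
(a) The map $D$ changes \eqref{adm} only by constants. The kernel of $\Theta$ vanishes at distance more than one from the diagonal. Averaging $\nu$ in $\xi$ over a short interval multiplies this kernel by a function bounded below on its support.

The averaged density, restricted to $S$, satisfies \eqref{adm} with the weight $C(w+m)$ restricted to a neighborhood of $S$. For $|\Xi|\ge1$ this is inherited, and for $|\Xi|<1$ it holds because the density is now $O(m)$. So it is $O(m)$ times a bounded sum of translates of admissible densities, which gives the first claim.

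The function $\pi_f^n(\sigma,\cdot)\ge0$ has spectrum in $[-n,n]$. Hence the sum of its suprema over unit intervals is bounded by a multiple of its integral. This gives the second claim.

(b) Let $\|g\|_2=1$. By Plancherel's theorem, the fourth power of the norm is $C\int\pi_f(z)\pi_g(Dz)\,dz$ for a diagonal $D$. The density $\pi_g$ satisfies \eqref{adm} with $w(\sigma)=C\int|g(x)g(x-\sigma)|^2dx$. Indeed, partition the line into intervals $J$ of length $1/|\Xi|$. Then
\[
\int_\Xi\pi_g\,d\xi\lesssim|\Xi|\sum_J\Big(\int_J|g(x)g(x-\sigma)|\,dx\Big)^2\le|\Xi|\sum_J\int_J|g|^2\int_{J-\sigma}|g|^2.
\]
Now use $\int\pi_f\nu=\langle\Theta f,f\rangle\le\|\Theta\|_{S_2}$ and (a).
\end{proof}

An \emph{atom of level} $\kappa\in(0,1]$ on $[0,1]$ is the restriction to $[0,1]$ of
\[
a=a[c]=\mathfrak n\int W_z\big(c(z)\cdot\phi\big)\,\nu(z)\,dz.
\]
Here $\phi=(\phi_1,\dots,\phi_\rho)$ is orthonormal in $L^2(\mathbb R)$, $c(z)\in\mathbb C^\rho$ has length at most one, and $\nu$ is supported in $|\sigma|\le1$. There are two types.
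\begin{itemize}
\item[I.] The density $\nu$ is admissible with mass $\epsilon$, the number $\lambda=(\kappa\rho^{1/2}/\epsilon)^{1/2}$ is at most one, and $\mathfrak n=1/(\lambda\epsilon)$.
\item[II.] We have $\rho=1$, $\int\nu\le1$, $\nu\le\kappa^{-12}$ and $\mathfrak n=\kappa^{-1/20}$. We put $w=\int\nu\,d\xi$.
\end{itemize}
For type I, note that $\mathfrak n\rho^{1/2}=\lambda/\kappa$, $\rho\le\kappa^{-2}$ and $\epsilon^2/\rho\ge\kappa^2$. Every atom has $\|a\|_2\le\kappa^{-1/2}$. Atoms on other intervals are defined by an affine change of variable.

We call $f$ \emph{$\kappa$-uniform} on $I$ if $\|f\|_I\le1$ and $|\fint_If\bar a|\le1$ for all atoms of level $\kappa$ on $I$. This implies uniformity at every larger level, and $1$-uniformity just means $\|f\|_I\le1$. Uniform on a tree means uniform on each member.

From now on $R$ is a large parameter, all levels are at least $1/R$, and $L$ denotes a varying quantity of the form $C(\log R)^C$.

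\begin{lem}\label{unif}
If $f$ is supported in $[0,1]$ and $\kappa$-uniform there, then $N(f)^2\le L\kappa$ and $\int\pi_f^{101}\le2\kappa^{10}$.
\end{lem}

\begin{proof}
Let $\nu$ be admissible, let $\phi$ consist of the first $\rho$ eigenvectors of $\Theta$, and let $u(z)=\langle W_z^*f,\phi\rangle$. Test $f$ against the atom with $c=u/|u|$ and $\nu$ restricted to $\{|u|>t\}$. This gives $t^2\nu\{|u|>t\}\le\kappa\rho^{1/2}$, which is trivial when $\lambda>1$. So the first $\rho$ eigenvalues sum to at most $L\kappa\rho^{1/2}$. Since $\tr\Theta\le1$, the first claim follows.

Atoms of type II with $\phi=f/\|f\|_2$ show that $|\{\pi_f>\kappa^{1/10}\}|\le\kappa^{12}$. This gives the second claim.
\end{proof}

Expanding the kernel of $\Delta_I$ in a Fourier series and using Lemma~\ref{loc}(b), we obtain
\begin{equation}\label{single}
|\Delta_I|\le L\kappa^{1/4}
\end{equation}
if one input is $\kappa$-uniform and the others have size at most one.

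Fix an atom on $[0,1]$ and a large power $R_1$ of $R$. Put
\[
\bar w=(\M w)^{1-1/\log R_1},\qquad F(x)=\int_{|\sigma|\le C}\bar w(\sigma)\big(1+\rho^{-1/2}\M_2\phi(x-\sigma)\big)^{3/2}d\sigma.
\]
By the theorem of Coifman and Rochberg \cite{CR}, $\M\bar w\le L\bar w$ and $\M F\le LF$. Also $\int_{|\sigma|\le C}\bar w+\int_0^1F\le L$. Dyadic intervals in the variable $\sigma$ are called \emph{windows}. Let $S_\iota$ be the maximal windows in $\{\M w>R_1\}$. On any window $S$ not contained in this set, the averages of $w$ over the dilates of $S$ are $O(\inf_S\bar w)$.

The windows $S_\iota$ are negligible below their own scale. Let $|c'|\le1$, and let $h$ satisfy $\|h\|_I\le1$ whenever $|I|=|S_\iota|$. Cauchy--Schwarz and Plancherel's theorem in $\xi$ give
\[
|\langle a[c'\mathbf 1_{S_\iota}],h\rangle|\lesssim\mathfrak n\big(\|\nu\|_\infty\,\nu(S_\iota\times\mathbb R)\,|S_\iota|\,\rho\big)^{1/2}.
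\]
The sum over $\iota$ is at most $R^CR_1^{-1/2}$. By Kolmogorov's inequality, so is the integral of
\[
\mathcal N(x)=\sum_\iota\sup\big\{\|a[c'\mathbf 1_{S_\iota}]\|_I:x\in I,\ |I|\le|S_\iota|\big\}.
\]
Next, for $x\in I$ we have $\|a[c']\|_I\lesssim\mathfrak n\int|c'|\,\M_2\phi(x-\sigma)\,\nu\,dz$. The values of $\M_2\phi$ above $t$ contribute a function whose integral is $O(\mathfrak n\rho/t)$.

Below we use at most $R^C$ choices of $c'$ and truncations of $\phi$, with $C$ independent of $R_1$. So we can fix $R_1$, a constant $C_0$, and a set of measure at most $R^{-10}$ such that every $I$ not contained in this set satisfies
\begin{equation}\label{reg}
\fint_I\mathcal N\le R^{-10},\qquad\|a[c']\|_I\le R^{-10}\ \text{ whenever }\int|c'|\nu\le R^{-C_0}.
\end{equation}
The second assertion holds for all $c'$. A tree of such intervals is called \emph{regular} for $a$. We put $\Gamma=\kappa^{-1/200}$.

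\begin{lem}\label{atom}
Let $\Sc$ be a regular tree with top $J$, and let $f,g,h$ have size at most one. Then
\[
\Lambda_\Sc(a[c'],f,g,h)\le L\Big(\mathfrak b\fint_JF+AR^{-10}\Big)|J|
\]
with the following values of $\mathfrak b$.

\emph{(i)} If $f$ is $\kappa'$-uniform, then $\mathfrak b=\kappa^{-1}\kappa'^{1/4}$ for type I and $\mathfrak b=\kappa^{-1/20}\kappa'^{1/4}$ for type II.

\emph{(ii)} If $a$ has type I and $f,g$ are $\kappa'$-uniform, then $\mathfrak b=\lambda(\kappa'/\kappa)\sup|c'|$.

\emph{(iii)} Suppose in addition that $\kappa'\le\kappa^{1/2}$, and that
\[
\int_{\sigma\in S}c'\otimes\bar c'\,\nu\,dz\le\Gamma\epsilon\,\bar w(S)/\rho
\]
for all windows $S$ at least as long as the shortest member of $\Sc$. Then $\mathfrak b=(\kappa'/\kappa)^{1/2}\kappa^{1/400}$.
\end{lem}

\begin{proof}
At scale $\ell$, remove from $\nu$ the windows $S_\iota$ with $|S_\iota|\ge\ell$. By \eqref{top} and \eqref{reg}, this costs $O(AR^{-10}|J|)$.

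We may assume that for each $I\in\Sc$, the set $CI\cap J$ is covered by boundedly many members of $\Sc$ of length comparable to $|I|$. This fails only if $CI$ meets a leaf much longer than $I$. Such $I$ cover at most half of $J$, and we restart on the maximal ones. The restarts form a sparse family, which is harmless since $\M F\le LF$. We set $f,g,h$ to zero outside $J$.

Put the atom in slot $1$ and call the other inputs $f_0,f_2,f_3$. Substitute $y_j=y_j'+k_j\sigma$, with $k_j=(b_j-b_0)/(b_1-b_0)$, and write $y_1=\alpha y_2+(1-\alpha)y_3$. The numbers $k_2,k_3,k_2-k_3,\alpha,1-\alpha$ are nonzero. The inputs become $\mathfrak n$ times the product of
\[
K_0=f_0(y_0')\phi_i(y_1'),\quad K_1=c_i'(z)e(\alpha\xi y_2)f_2(y_2),\quad K_2=e((1-\alpha)\xi y_3)f_3(y_3).
\]
These are kernels between the three spaces of points $z$ (with measure $\nu$), $(y_2',i)$ and $y_3'$. The derivatives in $\sigma,y_2',y_3'$ are multiples of $\partial_0,\partial_3,\partial_2$. Insert a partition of unity in $\sigma$ under these derivatives. This writes $|I|\Delta_I$ as a sum of terms $|Q|\Delta_Q$ of the kind in Section~2, with $Q=I\times S$ and $|S|=|I|$.

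The windows that have not been removed form trees. A square whose window borders both removed and remaining windows belongs to a sparse family, by the boundary count in Lemma~\ref{tri}. We estimate these squares one at a time by H\"older's inequality for Schatten norms, and the others by Lemma~\ref{tri}(a). It remains to compute the norms.

Put $m=L\inf_S\bar w$ and $\mathfrak g=\inf_Q\M_2\phi(x-\sigma)$. Then $\|K_0\|_{2,Q}\lesssim\mathfrak g$ and $\|K_1\|_{2,Q},\|K_2\|_{2,Q}\lesssim m^{1/2}$. Dilates of $Q$ are controlled through its ancestors. For (i), take $f_0=f$. Lemma~\ref{loc}(b) gives $\|K_0\|_{4,Q}\le L\kappa'^{1/4}\mathfrak g$.

For (ii) and (iii), take $f_0=h$. Rescale $Q$ to unit size and consider one covering interval at a time. The fourth power of the $S_4$ norm of $K_1$ is at most a constant times
\[
\iint_{\sigma,\sigma'\in CS}|\langle c'(z),c'(z')\rangle|^2\,\pi_f(D(z-z'))\,\nu(z)\nu(z')\,dz\,dz',
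\]
and similarly for $K_2$. Lemmas~\ref{loc} and~\ref{unif} give $\|K_1\|_{4,Q}\le L(m\kappa')^{1/2}\sup|c'|$ and $\|K_2\|_{4,Q}\le L(m\kappa')^{1/2}$. Since $\mathfrak n\rho^{1/2}=\lambda/\kappa$, this proves (ii).

For (iii), use $\pi_f\le\kappa'^{1/20}+\kappa'^{-5}\pi_f^{101}$. The same two lemmas give
\[
\|K_1\|_{4,Q}^4\lesssim m^2\big(\kappa'^{1/20}\Gamma^2\epsilon^2/\rho+\kappa'^5\big)\lesssim m^2\kappa^{1/100}\epsilon^2/\rho.
\]
As $(\epsilon^2/\rho)^{1/4}=\kappa^{1/2}/\lambda$, the claim follows.
\end{proof}

To make use of (iii) we need a combinatorial lemma. A \emph{range} is a dyadic interval of integers.

\begin{lem}\label{range}
Divide a tree into $n$ layers, numbered so that the number does not decrease on passing to subintervals. For each range $\omega$ of layers let $m_\omega\ge0$, and assume that $\fint_I\sum_\omega m_\omega\le\Sigma$ on the tree. Then there is a partition with packing $O(1+\log n+\Sigma/t)$, each piece of which lies in a range $\omega$. Either $\fint_Im_\omega\le t$ throughout the piece, or $\omega$ is a single layer.
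\end{lem}

\begin{proof}
Call an interval $I$ in the range $\omega$ bad for $\omega$ if $\fint_{I'}m_\omega>t$ for some $I'\supseteq I$ in that range. Assign $I$ to the largest range for which it is not bad. If there is none, assign it to an extra class attached to its layer.

Each class consists of trees with disjoint tops. Apart from the full range, these tops lie in maximal bad intervals for the parent range, or for the layer itself in an extra class. Fix $J$. Only $O(1+\log n)$ ranges contain the layer of $J$. For any other range $\omega$, the maximal bad intervals that are relevant lie inside $J$, and they have total length at most $t^{-1}\int_Jm_\omega$.
\end{proof}

\begin{lem}\label{shave}
Each atom $a$ on $[0,1]$ has a weight $Z_a\ge1+F$, with $\M Z_a\le LZ_a$ and $\int_0^1Z_a\le L$, such that the following holds if $a$ has type I.

Let $\theta,\zeta\in[1/R,1]$, and let $\T$ be a regular tree on which $\inf_IZ_a\le2Z_0$. Then $\T$ has a partition with packing $L\theta^{-2}$, and each piece carries a function $e$ of size at most
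\[
LZ_0\min(\theta/\lambda,\ \theta^2/\zeta).
\]
For every subtree $\Sc$ of the piece, with top $J$,
\[
\Lambda_\Sc(a-e,f,g,h)\le LZ_0\Big(\frac{\kappa'}\kappa\big(\kappa^{1/400}+\zeta\big)+AR^{-10}\Big)|J|
\]
whenever $\kappa\le\kappa'\le\kappa^{1/2}$, the functions $f,g$ are $\kappa'$-uniform, and $h$ has size at most one.
\end{lem}

\begin{proof}
For type II take $Z_a=1+F$. For type I, we may take $\zeta$ to be a power of two. We define decreasing projections $\Pi_S$ on $\mathbb C^\rho$. Compress $\int_{\sigma\in S}c\otimes\bar c\,\nu$ by the projection of the parent window (by the identity if $|S|=1$). Then discard the eigenspaces with eigenvalue above $\Gamma\epsilon\bar w(S)/\rho$. Put $c_\ell=\Pi_Sc$ on the windows of length $\ell$.

The increments of $c_\ell$ are pointwise orthogonal. So if $n_S$ dimensions are discarded at $S$, then $\sum n_S\bar w(S)\le\rho/\Gamma$. On a tree whose lengths lie between $l$ and $k\geq l$, we write
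\[
c=c_l+(c-c_k)+(c_k-c_l).
\]

Lemma~\ref{atom}(iii) applies to $c_l$. For $c-c_k$, let $\Pi(\sigma)$ project onto the span of the spaces discarded at all $S$ with $\sigma\in CS$. Then $\int\bar w\operatorname{rank}\Pi\le L\rho/\Gamma$. On each window of length $k$ we may replace $\phi$ by its projection to the spaces discarded so far. So the proof of Lemma~\ref{atom}(ii) applies with $F$ replaced by
\[
F'(x)=\rho^{-1/2}\int\bar w(\sigma)\,\M_2(\Pi(\sigma)^{T}\phi)(x-\sigma)\,d\sigma,\qquad\int_0^1F'\le L\Gamma^{-1/2}.
\]

For the last term, group the lengths into $R^C$ consecutive layers such that $\int|c_k-c_l|^2\nu\le R^{-2C_0}$ within each layer. For a range $\omega$ with extreme lengths $k,l$, set $\delta=c_k-c_l$ and
\[
\mu_\omega=\epsilon^{-1}\int|\delta|^2\nu,\qquad m_\omega(x)=\epsilon^{-1}\int|\delta(z)\cdot\phi(x-\sigma)|^2\nu(z)\,dz.
\]
Then $\int m_\omega=\mu_\omega$ and $\sum_\omega\mu_\omega\le L$. Put
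\[
Z_a=1+F+\Gamma^{1/2}F'+\Big(\M\sum_\omega m_\omega\Big)^{1/2}.
\]
Apply Lemma~\ref{range} to $\mu_\omega+Z_0^{-2}m_\omega$, with $t=\theta^2$.

On a single layer take $e=a[\delta]$, which has size at most $R^{-10}$ by \eqref{reg}. Otherwise take $e=a[\delta\mathbf 1_{\{|\delta|>\zeta/\lambda\}}]$. Lemma~\ref{atom}(ii) handles the rest of $\delta$. The set $\{|\delta|>\zeta/\lambda\}$ has $\nu$-measure at most $\epsilon\min(1,\mu_\omega\lambda^2/\zeta^2)$. Cauchy--Schwarz therefore gives
\[
|e|\le m_\omega^{1/2}\min(1/\lambda,\ \mu_\omega^{1/2}/\zeta).\qedhere
\]
\end{proof}

The last lemma of this section shows that, with two structured inputs, polynomially many stopping times reduce the form to a single scale.

\begin{lem}\label{rank}
Let $\T$ be a tree. Let $s,s'$ have size at most $R$, and let each be a combination, with coefficients at most one, of at most $R^2$ atoms. Assume that these atoms live on intervals containing the top and that $\T$ is regular for them. Suppose that for all $I\in\T$, the kernel $(s\mathbf 1_I)(y_0)(s'\mathbf 1_I)(y_1)$ in the variables $(y_2,y_3)$ has operator norm at most $\beta|I|$.

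Then $\T$ has a partition with packing $R^C$ such that
\[
\Lambda_\Sc(s,s',g,h)\lesssim(\beta+A/R)|J|
\]
for every subtree $\Sc$ of a piece, with top $J$, and all $g,h$ of size at most one.
\end{lem}

\begin{proof}
\emph{Step 1: bounded weights.} For each atom, group the lengths into $R^C$ layers so that the windows $S_\iota$ that first appear after the start of a layer have total mass at most $R^{-C_0}$. On each layer, delete all $S_\iota$ at least as long as its shortest length. By \eqref{reg}, this changes the atom by a function of size $O(R^{-10})$, which costs $O(A/R)$ in total. At the scales of the layer, the $\sigma$-marginal of what remains has averages $O(R_1)$.

\emph{Step 2: finite rank.} Take a component $\phi$ of an atom of $s$ and a component $\phi'$ of an atom of $s'$. Let $B=\phi(y_0)\phi'(y_1)$, viewed as a kernel in $(y_2,y_3)$. The product $s(y_0)s'(y_1)$ is a sum of at most $R^C$ averages, over $z$ and $z'$, of translates of such kernels, multiplied by modulations in $y_2$ and in $y_3$.

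Fix $\eta=R^{-C}$ with $C$ large. Consider the kernels with operator norm at most $\eta\ell$ on every dyadic square of side $\ell$. They form a convex set that shrinks as $\ell$ decreases. Let $B_\ell$ be the $L^2$ projection of $B$ onto it. Successive differences are square summable. So after splitting into $O(\eta^{-2})$ further layers, we have $\|B_k-B_l\|_2\le\eta\|B\|_2$ for the extreme lengths $k\ge l$ of each layer. Write
\[
B=(B-B_k)+(B_k-B_l)+B_l.
\]

For the last two terms, freeze $z$ and argue as in Lemma~\ref{atom}, with the term in question as $K_0$. Use its $S_2$ norm for $B_k-B_l$. For $B_l$, use the bound $(\eta\M_2B_l)^{1/2}$ for its $S_4$ norm. The two shifts $\sigma,\sigma'$ parametrize the plane, and their weights have bounded averages. So by Kolmogorov's inequality, the resulting majorants have average at most $R^CR_1^2\eta^{1/4}$ over \emph{every} $J$ in the layer. These terms therefore contribute at most $|J|/R$ to the form. They also contribute at most $|J|/R$ to the operator norm on $J\times J$.

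The kernel $B-B_k$ has trace norm at most $\|B\mathbf 1_Q\|_2^2/(\eta k)$ on each square $Q$ of side $k$. Insert its singular value decompositions and average over the shifts in the same way. On each piece, the remaining kernel takes the form $\Phi(y_2)\cdot\Phi'(y_3)$, where $\Phi,\Phi'$ are Hilbert space valued functions of size at most $R^C$.

\emph{Step 3: one scale.} The operators $G_I=\fint_I\Phi\otimes\bar\Phi$ and $G_I'=\fint_I\Phi'\otimes\bar\Phi'$ are dyadic martingales, bounded by $R^C$ in $S_2$. Stop whenever either has moved by $\eta'=R^{-C'}$. This has polynomial packing.

Fix $j$ so that, for a central $j$th descendant $I'$ of $I$, the condition $y_2,y_3\in I'$ forces $y_0,y_1\in I$. Intervals within $j$ generations above a stopping interval become singleton pieces, which the hypothesis handles directly. On the other pieces, $G_I$ and $G_I'$ stay within $\eta'$ of fixed operators $G,G'$, even $j$ generations further down. The hypothesis, applied on $I'\times I'$, gives
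\[
\big\|(G+\eta')^{1/2}(\bar G'+\eta')^{1/2}\big\|\lesssim\beta+1/R.
\]

The function $u=(G+\eta')^{-1/2}\Phi g$ satisfies $\|\fint_Iu\psi\|\lesssim\sup|\psi|$ on all members and leaves of $\Sc$. It follows that, for integers $n\ne0$,
\[
\sum_{I\in\Sc}|I|\,\Big\|\fint_Iu(y)e(ny/|I|)\,dy\Big\|^2\lesssim n^2|J|.
\]
To see this, replace $u$ on each leaf by its mean. The result is bounded, so Bessel's inequality applies to it. The error at $I$ is $O(|n|\sum|J'|^2/|I|^2)$, summed over the leaves $J'\subset I$, and this is square summable by Cauchy--Schwarz. The same holds for $\Phi'h$.

Finally, expand the kernel of $\Delta_I$ in a Fourier series on $I\times I$. Only terms with both frequencies nonzero occur, because of the derivatives $\partial_2\partial_3$. Cauchy--Schwarz finishes the proof.
\end{proof}

\section{Estimates for the local forms}

This section is devoted to the following estimate, in which $\gamma=10^{-13}$.

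\begin{thm}\label{local}
Let $\T$ be a tree with top $J$, and let the four inputs have size at most one. If one of them is $\tau$-uniform on $\T$, then $\Lambda_\T\lesssim\tau^\gamma|J|$.
\end{thm}

Let $A'$ be the best constant here for trees with at most $K$ generations. It is finite by \eqref{single}. We show that $A'\lesssim A$, and then that $A\lesssim1$. We start with a decomposition of the inputs.

\begin{lem}\label{corona}
Fix boundedly many functions of size at most one on $\T$, boundedly many levels, and $\theta\in[R^{-1/2},1]$. Let $\mu_I\ge0$ satisfy $\sum_{I\subseteq J}|I|\mu_I\le\Sigma|J|$ for all $J$. Then $\T$ has a partition with packing $L\theta^{-2}$ into \emph{blocks} and \emph{discarded trees}. A discarded tree with top $J$ has
\[
\sum|I|\mu_I\lesssim(\Sigma/R+\max\mu)|J|.
\]
On each block, each function splits at each level $\kappa$ as $s+d+r$, with the following properties.

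\emph{(a)} The function $d$ has size at most $\theta$, and $r/L$ is $\kappa$-uniform. If the function is itself $\kappa$-uniform on $\T$, then $s=d=0$.

\emph{(b)} We have $s=\kappa\sum a$, where the $a$ are atoms of level $\kappa$ on intervals containing the top of the block. The block is regular for them, and $\kappa\sum_a\fint_IZ_a\le L$ on it.

\emph{(c)} Let $\Sc$ be a subtree of the block, with top $J$, and let $f,g,h,\kappa'$ be as in Lemma~\ref{shave}. Suppose that $\Lambda_{\Sc'}(e,f,g,h)\le D|J'|$ for every subtree $\Sc'$ of $\Sc$, with top $J'$, and every $e$ of size at most one. Then
\[
\Lambda_\Sc(s,f,g,h)\le L\Big(\frac{\kappa'}\kappa\big(\kappa^{1/400}+\theta^{11/10}\big)+AR^{-10}+\theta^{9/10}D\Big)|J|.
\]
\end{lem}

\begin{proof}
Normalize the top to length one. It suffices to treat the intervals not contained in some set of measure at most $1/2$, since we can restart inside that set.

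Put $I$ in layer $i$ if $\sum_{I'\supsetneq I}\mu_{I'}$ lies in $[i-1,i)\cdot8\Sigma/R$. Intervals beyond layer $R$ cover measure at most $1/8$, and we remove them.

For each function $f$ and level $\kappa$, start from $r_0=f$. At stage $i$, suppose that $\operatorname{Re}\fint_Ir\bar a>1$ for an atom $a$ on an interval $I$ in \emph{any} of the first $i$ layers. Then replace $r$ by $r-\kappa a$. This lowers $\|r\|_2^2$ by at least $\kappa|I|$, so the stage ends, with a function $r_i$. Moreover $\kappa\sum_a|I_a|\le1$, where $I_a$ is the interval of $a$. Since $r_j$ has correlation at most one with all atoms used up to stage $j$,
\[
\|r_i-r_j\|_2^2\le3\big(\|r_i\|_2^2-\|r_j\|_2^2\big)\qquad(i<j).
\]

For a range $\omega=(i,j]$, let $m_\omega$ be the sum of $|r_i-r_j|^2$ over all functions and levels. Then $\int\sum_\omega m_\omega\le L$. Remove the intervals on which
\[
\sum_\omega m_\omega+\kappa\sum_aZ_a\mathbf 1_{I_a}
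\]
has average above a large $L$, together with their descendants. Remove also the intervals that are not regular for some atom. On what remains, every $r_j$ has size at most $L$, since $f-r_j$ is a sum of $O(\log R)$ differences over ranges.

Apply Lemma~\ref{range} with $t=\theta^2$, and discard the pieces on which the bound for $m_\omega$ fails. Each of them lies in a single layer. On the other pieces take $s=f-r_i$, $d=r_i-r_j$ and $r=r_j$. This gives (a) and (b).

For each atom of type I, stop whenever $\inf_IZ_a$ doubles, and apply Lemma~\ref{shave} with $\zeta=\theta^{11/10}$. Let $\varsigma_I=\kappa\sum\inf_IZ_a$, summed over the atoms for which $I$ is the top of a piece. Then $\sum_{I\subseteq J}|I|\varsigma_I\le L\theta^{-2}|J|$. Refine the blocks so that along each chain, the sum of $\varsigma_I$ strictly below the top is at most one. This adds $L\theta^{-2}$ to the packing.

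On any subtree with top $J$, the pieces of all the atoms now have total length at most $L|J|$ when weighted by $\kappa Z_0$. Summing Lemma~\ref{shave}, and Lemma~\ref{atom}(i) for type II, gives (c).
\end{proof}

Let $\tau$ be small, and let $\theta=\tau^\alpha$ with a fixed $\alpha\in(0,10^{-6}]$. Take $R=\tau^{-1000/\gamma}$, and use the levels
\[
\kappa_n=\tau^{1/100}\theta^{(n-1)/20},\qquad1\le n\le n_*,
\]
where $n_*$ is the first index with $\kappa_{n_*}\le\tau^{100/\gamma}$. Their number is bounded, and $\kappa_n^{1/400}\le\theta^{25}$.

On a block of Lemma~\ref{corona}, write $f=s^n+d^n+r^n$ at level $\kappa_n$, and put $r^0=f$ and $s^0=d^0=0$. Then $f=r^{n_*}+\sum_nP^n$, where the \emph{packet} of index $n$ is
\[
P^n=r^{n-1}-r^n=(s^n-s^{n-1})+(d^n-d^{n-1}).
\]
We call the two brackets its \emph{structured part} and its \emph{drift}. For $n\ge2$, the function $P^n/L$ is $\kappa_{n-1}$-uniform. If $f$ is $\tau$-uniform, then $P^1=0$ and every $P^n/L$ is $\tau$-uniform.

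\begin{prop}\label{two}
Let $P,P'$ be packets of index at least $2$. On every subtree $\Sc$ of the block, with top $J$, and for all $g,h$ of size at most one,
\[
\Lambda_\Sc(P,P',g,h)\le LA\theta^{1/4}|J|.
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{rank} to the two structured parts. By Lemmas~\ref{loc}(b) and~\ref{unif}, we may take $\beta=L\theta$. So there is a partition with packing $R^C$ such that the form is at most $LA\theta|J|$ on subtrees of its pieces. By restarting, we may assume that each chain meets at most $R^C$ pieces.

Let $k=\lceil\theta^{-1/5}\rceil$. Let $D_i$ be the best constant over the subtrees in which each chain meets at most $k^i$ pieces. We have $D_0\le LA\theta$. We claim that
\[
D_i\le LD_{i-1}+LA\theta^{1/4}.
\]
This suffices, since $k^i\ge R^C$ for a bounded $i$.

Let $P$ have the smaller index $n$, and put $\kappa'=\kappa_n\theta^{-1/2}$. Apply Lemma~\ref{corona} to $g$ and $h$ at level $\kappa'$, with $\theta^{1/10}$ in place of $\theta$ and $\mu_I=|\Delta_I(P,P',g,h)|$. Refine the partition by cutting chains after every $k^{i-1}$ pieces. The packing is $L\theta^{-1/5}$, and the discarded trees are negligible by \eqref{single}.

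Split $g=s+d+r$ on each new block, and in the term with $d$ split $h$ as well. There are three kinds of terms, which we normalize by the length of the top.

If $g$ or $h$ is replaced by $s$, Lemma~\ref{atom}(i) and (ii) apply with the uniform functions $P,P'$. They give $LA\kappa_{n-1}/\kappa'=LA\theta^{9/20}$.

If $g$ or $h$ is replaced by $r$, then $r$ and $P'$ are $\kappa'$-uniform up to a factor $L$. Property (c) for the structured part of $P$, with $D=LA$, gives $LA\theta^{3/5}$. The drift of $P$ contributes $LA\theta$.

If both are replaced by $d$, the bound is $\theta^{1/5}D_{i-1}$. Multiplying these three bounds by the packing proves the claim.
\end{proof}

A \emph{$\theta$-path} is a partition with packing $L\theta^{-2}$, together with a function $e$ of size at most $\theta$ on each piece. In a form with a path as input, each $\Delta_I$ uses the function of the piece containing $I$.

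\begin{prop}\label{path}
Let $e$ be a $\theta$-path on a tree with top $J$. Let $f_1,f_2,f_3$ have size at most one, and let one of them be $\tau$-uniform. Then
\[
\Lambda_\T(e,f_1,f_2,f_3)\le L(A+A')\theta^{1/20}|J|.
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{corona} with $\mu_I=|\Delta_I(e,f_1,f_2,f_3)|$, and refine by the partition of $e$. The discarded trees are negligible by \eqref{single}. It suffices to bound the form on each block by $L(A+A')\theta^{2+1/20}$ times the length of its top.

Expand the three functions into packets. A term containing $r^{n_*}$ is at most $LA'\tau^{100}$. In any other term, order the packets by increasing index. Split the first into its structured part and its drift, and in the drift term split the second. This gives three terms.

The term with $e$ and two drifts is at most $LA\theta^3$.

A term with a structured part of index $1$ still contains a packet of the $\tau$-uniform function. By Lemma~\ref{atom}(i), it is at most $LA\tau^{1/4-1/100}$.

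If the second packet has index at least $2$, we do not split it. Proposition~\ref{two} then bounds the term with $e$, one drift and two packets by $LA\theta^{2+1/4}$.

There remains the term with $e$, a structured part of index $n\ge2$, and two packets of index at least $n$. Use (c) with $\kappa'=\kappa_{n-1}$, and with $D=LA\theta^{1/4}$ from Proposition~\ref{two}. The bound is
\[
LA\theta\big(\theta^{-1/20}\theta^{11/10}+\theta^{9/10}\theta^{1/4}\big)\le LA\theta^{2+1/20}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Take $\alpha=10^{-11}$. Apply Lemma~\ref{corona} to the four functions, with $\mu_I=|\Delta_I|$, and expand into packets. In each term, split a packet of least index. Its drift takes the place of $e$ in the preceding proof, and a structured part of index $1$ is treated as there. It remains to bound, on one block, a structured part of index $n\ge2$ against three packets of index at least $n$.

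By Lemma~\ref{atom}, the atoms of type II and those with $\lambda\le\theta^4$ contribute $LA\theta^3$. For each other atom, stop whenever $\inf_IZ_a$ doubles. Apply Lemma~\ref{shave} with $\theta_1=\theta^{200}$ in place of $\theta$, and with $\zeta=\theta_1^3$. The functions $a-e$ contribute at most
\[
LAZ_0\,\theta_1^{-2}\theta^{-1/20}\big(\kappa_1^{1/400}+\theta_1^3\big)\le LAZ_0\theta^3.
\]
The functions $e$ form $LZ_0\theta^{-4}$ times a $\theta_1$-path. Proposition~\ref{path}, with $\kappa_1$ in place of $\tau$, bounds their contribution by $L(A+A')Z_0\theta^6$. We sum over the atoms using (b), and then over the blocks. This gives
\[
\Lambda_\T\le L(A+A')\theta^{1/20}|J|\le L(A+A')\tau^{2\gamma}|J|.
\]
Here $L$ is a power of $\log(1/\tau)$. So for $\tau$ below a fixed $\tau_0$, the right side is at most $\frac12(A+A')\tau^\gamma|J|$. For larger $\tau$ we use the definition of $A$. Hence $A'\lesssim A$.

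Finally, let the inputs merely have size at most one. Let $\theta$ be small, and put $\kappa=1/R=\theta^{10/\gamma}$. Apply Lemma~\ref{corona} at this one level, with $\mu_I=|\Delta_I|$. Split $f_1$, then $f_2$ in the drift term, and then $f_3$. On a block, a term with $s$ is at most $L(\kappa^{-1}+AR^{-10})$, by Lemma~\ref{atom}(i) with $\kappa'=1$. A term with $r$ is at most $LA'\kappa^\gamma$. The term with three drifts is at most $A\theta^3$. A discarded tree contributes $O(A/R+1)$. Therefore
\[
A\le C_\theta+LA\theta.
\]
A small fixed $\theta$ gives $A\lesssim1$.
\end{proof}

\section{Variational estimates for smooth truncations}

In this section we prove the first part of Theorem~\ref{main}. Define $T_I$, supported in $I$, by $\int T_Ih=|I|\Delta_I(h,f_1,f_2,f_3)$. For a tree $\T$, let $\mathcal V_\T$ be the $q$-variation in $\ell$ of the sums $\sum_{I\in\T,\,|I|\ge\ell}T_I$. Fix $r_0\in(2,p_3)$.

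\begin{prop}\label{var}
Let $\T$ have top $[0,1]$. Let $f_1,f_2$ have size at most one, and let $\fint_I|f_3|^{r_0}\le1$ on $\T$. Then $\|\mathcal V_\T\|_r\lesssim1$ for all $q>2$ and $r<2$.
\end{prop}

We shall dualize the variation against functions that change from piece to piece and have sparse support. Let $g=g_\Sc$ be given on each piece $\Sc$ of a partition, and supported in the top of $\Sc$. Put $\tilde g=\sum_\Sc\pm g_\Sc$, with independent signs. Since $\E|\sum\pm x_i|\ge|x_j|$, we have
\begin{equation}\label{signs}
\Lambda_\T(g,f_1,f_2,f_3)\le\E\,\Lambda_\T(\tilde g,f_1,f_2,f_3).
\end{equation}

\begin{lem}\label{sparse}
Let the $f_j$ be as in Proposition~\ref{var}, and let $\delta>0$. Suppose that the partition has packing $M$, and that $\|g\|_I\le M^{-1/2}$ and $\fint_I|g|\le M^{-1/2-\delta}$ on each piece. Then $\Lambda_\T(g,f_1,f_2,f_3)\lesssim M^{-c}$ for some $c>0$.
\end{lem}

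\begin{proof}
Take $R=M$, $\theta=M^{-\alpha}$ and $\kappa=\theta^{10/\gamma}$, with $\alpha$ small. Apply Lemma~\ref{corona} to $f_1,f_2$ with $\mu_I=|\Delta_I(g,f_1,f_2,f_3)|$. Here $\Sigma\lesssim M^{1/2}$ and $\max\mu\lesssim M^{-1/2}$, so the discarded trees are negligible. Cut each chain after every $\theta^2M$ pieces of the given partition. This adds $O(\theta^{-2})$ to the packing. On a block with top $J$, the random sum formed from the pieces meeting the block now has $\E\|\tilde g\|_J\lesssim\theta$.

Split $f_1$, and in the drift term split $f_2$. We use \eqref{signs}, Theorem~\ref{local} and the stopping argument of \eqref{top}. They bound the term with two drifts by $O(\theta^3)$, and the terms with a uniform part by $L\theta^{10}$.

The other terms contain $f_3$ and a sum of atoms. In each atom, split $\phi$ at the height $t=M^{\delta/8}$, and follow the proof of Lemma~\ref{atom}.

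For the part with $|\phi|\le t$, put $g$ into $K_0$. By Schur's test, the normalized operator norm of $K_0$ is $O(tM^{-1/2-\delta})$. Its $S_2$ norm is $O(tM^{-1/2})$. We restart the pieces near their long leaves, as before, which at most doubles the packing. Lemma~\ref{tri}(b) then gives $L\kappa^{-1}tM^{-\delta/4}$. The removed windows cost $O(MR^{-10})$.

For the part with $|\phi|>t$, put $f_3$ into $K_0$ and use \eqref{signs}. Let $\delta'=2/r_0'-1\in(0,1)$. By Young's inequality, the operator norm of $K_0$ is $O(t^{-\delta'}\mathfrak g^{1+\delta'})$. Lemma~\ref{tri}(a) gives $L\kappa^{-2}t^{-\delta'/2}$; the exponent $3/2$ in $F$ was chosen to cover this case.

Both bounds are at most $\theta^3$ if $\alpha$ is small. Multiplying by the packing $L\theta^{-2}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{var}]
Let $E\subseteq[0,1]$. By duality,
\[
\int_E\mathcal V_\T\lesssim\sum_{I\in\T}|I|\,|\Delta_I(h_{|I|},f_1,f_2,f_3)|.
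\]
Here, for each $x$, the function $\ell\mapsto h_\ell(x)$ takes values $\alpha_i(x)$ on disjoint intervals of lengths and vanishes elsewhere, and $\sum_i|\alpha_i|^{q'}\le\mathbf 1_E$. In particular, its $q'$-variation is $O(\mathbf 1_E)$.

We define nested partitions, starting with the trivial one at $n=0$. The $n$th refines the previous one by stopping at $I$ when
\[
\fint_I|h_{|I|}-h_{|J|}|^{q'}>2^{-n},
\]
where $J$ is the current top. By the variation bound, it has packing $O(2^n)$. Its tops other than $[0,1]$ have total length $O(2^n|E|)$.

Let $h^n=h_{|J|}$ on the piece with top $J$, and let $g^n=h^n-h^{n-1}$. Then $h_{|I|}=h^0+\sum_{n\ge1}g^n$ on $I$. On its piece, $g^n$ is bounded and satisfies $\fint_I|g^n|^{q'}\lesssim2^{-n}$. It vanishes on the first piece.

Since $q'<2$, Lemma~\ref{sparse} bounds the form of $g^n$ by $O(2^{-cn})$. By \eqref{signs} and \eqref{top}, this form is also $O(|E|^{1/2})$, and so is the form of $h^0$. Summing over $n$ gives
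\[
\int_E\mathcal V_\T\lesssim|E|^{1/2}\log(2/|E|),
\]
which implies the claim.
\end{proof}

For a kernel $\psi$, put
\[
T^\psi_\varepsilon f(x)=\varepsilon^{-1}\int\psi(t/\varepsilon)\prod_{j=1}^3f_j(x-b_jt)\,dt.
\]

\begin{thm}\label{smooth}
Let the exponents be as in Theorem~\ref{main}, let $q>2$, and let $\|f_j\|_{p_j}\le1$. Then $\|V_q(H^\chi_\varepsilon f)\|_p\lesssim1$. For smooth $\psi$ supported in a fixed interval, $\|V_q(T^\psi_\varepsilon f)\|_p\lesssim\|\psi\|_{C^{110}}$.
\end{thm}

\begin{proof}
Divide a finite convex family of dyadic intervals into trees, stopping when one of the averages in Proposition~\ref{var} has grown by a large factor. The tops $J$ form a sparse family. On each tree, the normalized $L^r$ norm of $\mathcal V_\T$ is
\[
O\big(\inf_J\M_2f_1\,\M_2f_2\,\M_{r_0}f_3\big).
\]
For $p\le1$ we sum $p$th powers. For $1<p<2$ we take $r>p$ and use duality. In both cases, the variation of the partial sums of $\sum_IT_I$ is bounded in $L^p$.

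Suppose that $\psi=\vartheta''''$, with $\vartheta$ compactly supported. If $\sum_m\eta(x-m)=1$ is a smooth partition of unity, then
\[
\psi(t)=\sum_m\partial_0\partial_1\partial_2\partial_3[\eta(x-m)\vartheta(t)].
\]
After scaling by $2^k$, each term is a kernel of the kind in Section~3, for an interval of length $2^{k+C}$ in one of three shifted dyadic lattices. Hence the partial sums of $\sum_kT^\psi_{2^k}f$ have $q$-variation $O(\|\psi\|_{C^{100}})$ in $L^p$.

Write $\delta_\lambda\psi=\lambda^{-1}\psi(\cdot/\lambda)$. For $0\le n\le3$, choose a smooth compactly supported $\vartheta_n$ whose $n$th moment is one and whose other moments of order at most $3$ vanish. The previous paragraph applies to $\vartheta_n-2^{-n}\delta_2\vartheta_n$. For $n=0$, this bounds the variation of $T^{\vartheta_0}_{2^k}f$ by telescoping. For $n\ge1$ we have
\[
\vartheta_n=\sum_{j\ge0}2^{-nj}\delta_{2^j}(\vartheta_n-2^{-n}\delta_2\vartheta_n).
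\]
So for every $\psi$ of mean zero,
\begin{equation}\label{lq}
\Big\|\Big(\sum_k|T^\psi_{2^k}f|^q\Big)^{1/q}\Big\|_p\lesssim\|\psi\|_{C^{100}}.
\end{equation}
These two facts bound the variation of $T^\psi_{2^k}f$ for every $\psi$.

Next, $H^\chi_\varepsilon-H^\chi_{2\varepsilon}=T^\psi_\varepsilon$ for an odd kernel $\psi$. This $\psi$ is a fourth derivative plus $\vartheta-\delta_2\vartheta$, where $\vartheta$ is a combination of $\vartheta_1$ and $\vartheta_3$. Thus the variation of $H^\chi_{2^k}f$ is bounded too.

For the short variation, write $\varepsilon=\lambda2^k$ with $1\le\lambda\le2$. The derivative in $\lambda$ of either kernel is smooth, compactly supported and of mean zero. As in \cite{ZF}, we expand it in a Fourier series in $\lambda$ and apply \eqref{lq} to the coefficients.
\end{proof}

\section{Variational estimates for the error term}

The error term is $E_\varepsilon=T^D_\varepsilon$, where $D(t)=(\mathbf 1_{\{|t|>1\}}-\chi(t))/t$. So the following result completes the proof of Theorem~\ref{main}.

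\begin{thm}\label{rough}
Let $D$ be a compactly supported function of bounded variation, and let the exponents be as in Theorem~\ref{main}. For all large $q$,
\[
\|V_q(T^D_\varepsilon f)\|_p\lesssim\prod_{j=1}^3\|f_j\|_{p_j}.
\]
\end{thm}

\begin{proof}
By mollification, $D=\sum_{j\ge0}D_j$, where the $D_j$ have a common compact support and satisfy
\[
\|D_j\|_{C^n}\lesssim2^{nj},\qquad\|D_j\|_1\lesssim2^{-j}.
\]
Theorem~\ref{smooth} bounds $V_3(T^{D_j}_\varepsilon f)$ in $L^p$ by $O(2^{110j})$.

Choose $r>1$ with $p_i/r>2$ for all $i$. By H\"older's inequality,
\[
\sup_\varepsilon|T^{D_j}_\varepsilon f|\lesssim2^{-j/r'}\prod_{i<k}\M^{i,k}\big(|f_i|^{3r/2},|f_k|^{3r/2}\big)^{1/3r},
\]
where $\M^{i,k}$ is the bilinear maximal operator with slopes $b_i,b_k$. Lacey \cite{La} proved that it maps $L^{s}\times L^{s'}$ to $L^u$ whenever $1<s,s'\le\infty$ and $1/u=1/s+1/s'<3/2$. Our exponents exceed $4/3$, so the supremum has $L^p$ norm $O(2^{-j/r'})$.

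Since $V_q\le V_3^{3/q}(2\sup)^{1-3/q}$, the terms decay geometrically in $j$ when $q$ is large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{erg}]
Replacing $T$ by a power, we may assume that the $b_j$ are coprime. Extend functions on $\mathbb Z$ to $\mathbb R$ by making them constant on the intervals $[n-\delta,n+\delta]$ and zero elsewhere, with $\delta$ small. For $x$ within $\delta/2$ of an integer, only values $t\in n+U$ with $n\in\mathbb Z$ contribute. Here $U$ is an interval near the origin, depending on $x$, whose length is bounded below.

At $\varepsilon=N+\frac12$, the operators $H_\varepsilon$ and $T_\varepsilon^{\mathbf 1_{[0,1]}}$ therefore reproduce $|U|$ times the tail of the discrete series and the discrete average, respectively. The errors have increments with weights $O(N^{-2})$. Their total variation is bounded in $\ell^p$ by H\"older's inequality and the discrete form of Lacey's theorem, since $2p>1$. Theorems~\ref{main} and~\ref{rough} thus hold on $\mathbb Z$, and Calder\'on's transference principle gives the corollary.
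\end{proof}

\end{document}
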